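\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bS}{\mathbf S}\newcommand{\bA}{\mathbf A}
\newcommand{\bp}{\mathbf p}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
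\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\sA}{\mathsf A}
\newcommand{\e}{\varepsilon}\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\He}{H}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[One-sided compactifications of linear groups]
{Manin's and Peyre's conjectures for one-sided compactifications of linear algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be any connected linear algebraic group over a number field $K$, let $X$ be a smooth projective compactification of $\bG$ to which the left translations extend, and let $L$ be any big line bundle on $X$. We prove that the number of points of $\bG(K)$ of height at most $T$ has the order of magnitude $T^a(\log T)^{b-1}$ predicted by Batyrev and Manin. We then obtain an asymptotic formula and the limiting distribution of the points, with Peyre's constant and measure when $L=-K_X$. If the semisimple quotient of $\bG$ is isotropic, this second step uses a recent theorem of Takloo-Bighash, Tanimoto and Tschinkel on $\SL_n$. The proofs combine an entropy argument in the finite quotients of $\bG$ with adelic mixing for non-reductive groups.
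\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective uniruled variety over a number field $K$. Batyrev and Manin \cite{BM}, extending \cite{FMT}, proposed that the growth of the number of rational points of bounded height on $X$ is governed by the position of the polarization in the effective cone. Peyre \cite{Pe1}, and Batyrev and Tschinkel \cite{BT2}, added predictions for the leading constant and the limiting distribution.

For compactifications of linear groups, the classical results cover tori \cite{BT1}, vector groups \cite{CT1}, two-sided compactifications of unipotent groups \cite{ST}, and wonderful compactifications of adjoint groups. The last case is due to Shalika, Takloo-Bighash and Tschinkel \cite{STT} and to Gorodnik, Maucourant and Oh \cite{GMO}. In all of these works the group acts on both sides. With an action on one side only, the first results concerned the $ax+b$ group (see \cite{Wa}) and $\PGL_2$ \cite{TT}. Very recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} treated the anticanonical height on one-sided compactifications of semisimple groups and of solvable groups. For solvable groups that are neither tori nor unipotent they assume a normal crossings boundary. They also study some spherical varieties, and big line bundles in the unipotent setting.

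This paper treats all connected linear groups, all smooth one-sided compactifications and all big line bundles. The generality in the group is forced by the generality in the line bundle: even for semisimple $\bG$, the points may accumulate on the cosets of a subgroup that is neither reductive nor solvable.

\subsection{Height function}
Throughout, $\bG$ is a connected linear algebraic $K$-group of positive dimension, and $X$ is a smooth projective $K$-variety containing $\bG$ as a dense open subset, such that the left translations extend to an action on $X$. Nothing is assumed about right translations or about the singularities of the boundary. Let $L$ be a big line bundle on $X$ with a continuous adelic metric, and let $\He$ be the associated height. Put
$$N(T)=\#\{\gamma\in\bG(K):\He(\gamma)\le T\}.$$
Let $\Eff(X)\subset\Pic(X)_\R$ be the closed effective cone. Define
$$a=\min\{u\in\R:uL+K_X\in\Eff(X)\},$$
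and let $b$ be the codimension of the smallest face of $\Eff(X)$ containing $aL+K_X$.

\subsection{Asymptotic number of rational points}

\begin{Thm}\label{order}
There are $c_1,c_2>0$ such that, for all large $T$,
$$c_1T^a(\log T)^{b-1}\le N(T)\le c_2T^a(\log T)^{b-1}.$$
\end{Thm}

\begin{Thm}\label{main}
There is $c>0$ such that $N(T)\sim c\,T^a(\log T)^{b-1}$ as $T\to\infty$. For $L=-K_X$, the number $c$ is Peyre's constant.
\end{Thm}

\begin{Rmk}\label{dependence}
Let $R(\bG)$ be the solvable radical. When $\bG/R(\bG)$ is $K$-isotropic, the proofs of Theorems \ref{main} and \ref{distribution} use, in Lemma \ref{cusp} only, the case of $\SL_n$ of \cite[Theorem 2]{TTT}. We restate it as Theorem \ref{ttt}. That paper is a preliminary preprint, and its proof of this case rests on a height inequality of Vojta type (its Theorem $(V_0)$). We take the statement as a black box.

Theorem \ref{order} does not use \cite{TTT} for any $\bG$. Neither do Theorems \ref{main} and \ref{distribution} when $\bG/R(\bG)$ is anisotropic, for instance when $\bG$ is solvable. In contrast with \cite{STT,GMO}, we obtain no error term.
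\end{Rmk}

An equivariant resolution of an orbit closure gives the following answer to the counting problem formulated in the introduction of \cite{ST}. The asymptotic formula of \cite{GMO} is the case where $\bG$ is adjoint and $x_0$ is the identity matrix of a faithful representation with a unique maximal weight.

\begin{Cor}
Let $\iota:\bG\to\PGL_{n+1}$ be a $K$-morphism, and let $x_0\in\PP^n(K)$ have trivial stabilizer. For any height $\He$ on $\PP^n(K)$ there are $c>0$, $a\in\Q_{>0}$ and $b\ge1$ with
$$\#\{\gamma\in\bG(K):\He(\iota(\gamma)x_0)\le T\}\sim c\,T^a(\log T)^{b-1}.$$
\end{Cor}

\subsection{Distribution of rational points}

\begin{Thm}\label{distribution}
There is a probability measure $\mu$ on $X(\A)$ such that, for every $\varphi\in C(X(\A))$,
$$\lim_{T\to\infty}\frac1{N(T)}\sum_{\gamma\in\bG(K):\,\He(\gamma)\le T}\varphi(\gamma)=\int\varphi\,d\mu .$$
For $L=-K_X$, it is the normalized restriction of Peyre's measure to the closure of $\bG(K)$.
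\end{Thm}

We call $L$ \emph{rigid} if $aL+K_X$ has Iitaka dimension zero. This condition plays the role of saturation in \cite{GMO}. For rigid $L$ the measure $\mu$ is given by a sum over automorphic characters, see \eqref{formula}. In general it is a convex combination of such measures, carried by the closures of the cosets of a subgroup.

\subsection{Counting and volume heuristic}
Following \cite{Pe2,TTT}, we count points whose heights with respect to all boundary divisors lie in a translate of a fixed box. This count is the average of a test function on $\bG(\A)/\bG(K)$ over a random adele $x$, see \eqref{unfold}. The components of $x$ at different primes are essentially independent, so $x$ is reached by a sequence of steps to Hecke neighbours. The count agrees with the adelic volume if $x$ becomes equidistributed, apart from the constraints imposed by automorphic characters.

With a two-sided action, each step is a full Hecke operator. With a one-sided action, only a subvariety of the neighbours at $p$ is allowed, possibly a single point. The result of the step then depends on the \emph{frame} at $p$, that is, on the class modulo a power of $p$ of the rational element which moves the current adele into a fundamental domain.

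\subsection{Frames and adelic mixing}
We show that the steps at large primes make the frames at smaller primes nearly uniform (Proposition \ref{frames}). Steps at those smaller primes then act as full Hecke operators, and a mixing estimate (Theorem \ref{mixing}) applies. Used at a decreasing sequence of scales, the same estimate keeps $x$ out of the cusp.

For semisimple groups and the anticanonical height, a plan of this kind is carried out in \cite[Part V]{TTT}. That work involves frames, comparison with Hecke operators, successive cusp bounds starting from a sublinear one, and the subspace singled out by a gap between successive minima. Three ingredients let us handle arbitrary $\bG$ and $L$:
\begin{enumerate}
\item rigidity of $L$ forces the steps to escape from subvarieties (Lemmas \ref{gap} and \ref{steps});
\item an entropy inequality holds in the groups $\bH(\Z/p^j)$, for a central extension $\bH$ of $\bG$, with no semisimplicity assumption (Proposition \ref{finite});
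\item the mixing estimate of \cite{GMO} extends to groups with a unipotent radical.
\end{enumerate}
The second uses the method of Bourgain and Gamburd \cite{BG} and the product theorem \cite{BGT,PS,EMPS}. We combine it with the conditioning trick of Montanari \cite{Mo} and Raghavendra and Tan \cite{RT}.

\subsection{Organization of the paper}
Section \ref{s-prelim} fixes notation. Section \ref{s-cone} studies random lattices and the effective cone. Sections \ref{s-mixing} and \ref{s-volume} contain the mixing estimate and the volume computations, and Section \ref{s-frames} treats frames. The rigid case is completed in Section \ref{s-rigid} and the general case in Section \ref{s-fib}. Section \ref{s-peyre} identifies the constant.

\section{Notations and Preliminaries}\label{s-prelim}

Restriction of scalars preserves our hypotheses, the heights, the invariants $a$ and $b$, and Peyre's constant and measure \cite{Lo}. We therefore assume $K=\Q$. The letters $c$ and $C$ denote positive constants that may change from line to line. We write $e=\prod e_v$ for the standard character of $\A/\Q$, and $|\cdot|$ for the $\ell^1$-norm of a real vector. For an element $g$ of a linear group over $\Q_v$, we let $\|g\|_v$ be the larger of the norms of $g$ and $g^{-1}$ in a fixed faithful representation.

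\subsection{}
Since $\bG$ is affine, $X\setminus\bG$ is a union of prime divisors $D_\alpha$, $\alpha\in J$. Let $F_\alpha$ be the field of definition of a geometric component of $D_\alpha$. As $\Pic(\bG)$ is finite, $\Pic(X)_\R$ is the quotient of $\R^J$ by the span of the divisors of the $\Q$-characters of $\bG$. Thus $\Pic(X)_\R^\vee\subset\R^J$. Let $-\sum\kappa_\alpha D_\alpha$ be the divisor of a left invariant top form on $\bG$.

Choose adelic metrics on the $\cO(D_\alpha)$. Let $h_{\alpha,v}$ be minus the logarithm of the norm of the canonical section, normalized by $h_{\alpha,v}(1)=0$. Put $h_v=(h_{\alpha,v})_\alpha$ and $h=\sum_vh_v:\bG(\A)\to\R^J$. On $\bG(\Q)$ the map $h$ stays within bounded distance of $\Pic(X)_\R^\vee$. The base locus of a nonempty complete linear system is $\bG$-stable, and so it misses $\bG$. Hence, if $M=\sum m_\alpha D_\alpha$ has effective class,
\begin{equation}\label{below}
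\langle M,h(\gamma)\rangle\ge-O_M(1)\qquad(\gamma\in\bG(\Q)).
\end{equation}

\subsection{}
Let $S\ni\infty$ be a sufficiently large finite set of places. In particular, the objects we fix have good reduction outside $S$. Put $\bG_S=\prod_{v\in S}\bG(\Q_v)$, $\cK_p=\bG(\Z_p)$ and $\cK^S=\prod_{p\notin S}\cK_p$. We may assume $\bG(\A)=\cK^S\bG_S\bG(\Q)$.

For $p\notin S$ the function $h_p$ is left $\cK_p$-invariant. Let $dg_p$ be the left Haar measure giving $\cK_p$ mass one, and put $\omega_p=e^{-\langle\kappa,h_p\rangle}dg_p$. This is proportional to Weil's measure on $X(\Z_p)$. For a prime $\fp\mid p$ of $F_\alpha$ of degree one, define the \emph{tube} $\Omega_\fp$ as the set of $x\in X(\Z_p)$ that meet the boundary with total multiplicity one, on the component of $D_\alpha$ labelled by $\fp$. Let $\Omega_p'$ be the complement in $\bG(\Q_p)$ of $\cK_p$ and all tubes. For some $c>0$,
\begin{equation}\label{local}
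\omega_p(\Omega_\fp)=p^{-1}+O(p^{-3/2}),\qquad\int_{\Omega'_p}e^{c|h_p|}\,d\omega_p\ll p^{-3/2}.
\end{equation}
The first estimate follows from the Lang--Weil bound. The second follows from H\"older's inequality, since $\omega_p(\Omega_p')\ll p^{-2}$, and $\int e^{4c|h_p|}d\omega_p\ll1$ by a computation on a log resolution (see \cite{CT2}).

\subsection{}\label{cover}
Let $\cA\subset J$ be such that the geometric components of the $D_\alpha$, $\alpha\notin\cA$, are linearly independent in $\Pic(X_{\bar\Q})$. We shall use $\cA=J$ and the set defined in \S\ref{rigid}. Put $Y=X\setminus\bigcup_{\alpha\notin\cA}D_\alpha$ and
$$\cV=\R^\cA\cap\Pic(X)^\vee_\R,$$
$$\Xi=\{x\in\bG(\A):x_v=1\text{ for }v\in S,\ x_p\in Y(\Z_p)\text{ for }p\notin S\}.$$
We give $\Xi$ the measure $\omega=\prod_{p\notin S}\omega_p$. Only the coset $\cK^Sx$ will matter. The \emph{primes of $x$} are the $p\notin S$ with $x_p\notin\cK_p$.

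Let $\mathcal T\to X$ be the universal torsor that is trivial at $1$. Its restriction to $\bG$ is a central extension $\tilde\bG$ of $\bG$ by a torus, and $\tilde\bG$ is quasi-trivial \cite[\S5]{Co}. In particular its derived group is an extension of a simply connected semisimple group $\bS$ by a unipotent group. The equations of the boundary divisors on $\mathcal T$ are characters. They define maps $\chi_\alpha:\tilde\bG\to\Res_{F_\alpha/\Q}\mathbb G_m$ whose product is the maximal toric quotient of $\tilde\bG$.

Let $\bH$ be the common kernel of the $\chi_\alpha$ with $\alpha\notin\cA$. It is connected, and by the assumption on $\cA$ the map $\pi:\bH\to\bG$ is surjective, with central kernel. We write $\bH'$ for its derived group. Then
$$\bH^\ab=\bH/\bH'=\prod_{\alpha\in\cA}\Res_{F_\alpha/\Q}\mathbb G_m\times\mathbb G_a^q,$$
where $\mathbb G_a^q$ is the largest vector quotient of $\bG$. For $v\in\cV$ there is $z(v)\in(\ker\pi)(\R)$ with $|N\chi_\alpha(z(v))|=e^{v_\alpha}$ for all $\alpha\in\cA$.

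By Lang's theorem and Hensel's lemma, points of $X(\Z_p)$ lift to $\mathcal T(\Z_p)$. So we can choose the representative of each coset in $\Xi$ in the form $x=\pi(\hat x)$, prime by prime, with the following properties: $\hat x_p\in\bH(\Q_p)$ equals $1$ unless $p$ is a prime of $x$; the element $\chi_\alpha(\hat x_p)$ generates the ideal along which $x_p$ meets $D_\alpha$; and $\log\|\hat x_p\|_p\ll|h_p(x)|$.

\subsection{}
Let $V$ be a representation of $\bG$ over $\Q$ with a fixed basis. The basis gives norms on the exterior powers of $V\otimes\Q_v$, Euclidean for $v=\infty$. For $x\in\bG(\A)$ and a $\Q$-subspace $U\subset V$ with Pl\"ucker vector $w$, put
$$\deg_xU=-\sum_v\log\|x_vw\|_v,\qquad\deg_x0=0.$$
Then $\deg_{x\gamma}U=\deg_x\gamma U$ for $\gamma\in\bG(\Q)$, and
\begin{gather}
\deg_x(U+U')+\deg_x(U\cap U')\ge\deg_xU+\deg_xU',\label{super}\\
|\deg_{gx}U-\deg_xU|\ll|h(g)|\qquad(g\in\Xi).\label{lip}
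\end{gather}
See \cite{Gr} for \eqref{super} and the resulting Harder--Narasimhan filtration. The bound \eqref{lip} holds because the matrix coefficients of $V$ have poles of bounded order.

Let $m_\alpha(U)\in\Z$ be the order of the pole of $g\mapsto gw$ along $D_\alpha$, and put $M_U=\sum m_\alpha(U)D_\alpha$. The coordinates of $gw$ are sections of $\cO(M_U)$, so $M_U$ has effective class. For fixed $V$, only finitely many divisors $M_U$ occur.

Let $\mathfrak s$ be the Lie algebra of $\bG/R(\bG)$. The \emph{depth} of $x$ is
$$d(x)=\max_{U\subset\mathfrak s}\deg_xU\ge0 .$$

\begin{Lem}\label{reduce}
For $x\in\Xi$ and $v\in\cV$ there is $\hat\gamma\in\bH(\Q)$ such that $\hat x_p\hat\gamma\in\bH(\Z_p)$ for $p\notin S$, $\|\hat\gamma\|_p\ll1$ for finite $p\in S$, and
$$\log\|z(v)\hat\gamma\|_\infty\ll1+d(x)+|h(x)-v|.$$
Consequently $\deg_xU\ll1+d(x)+\dist(h(x),\cV)$ for all subspaces $U$ of a fixed representation of $\bG$.
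\end{Lem}

\begin{proof}
Move $z(v)\hat x$ into an adelic Siegel set of $\bH$ \cite{Bo}. Up to bounded factors, the resulting point lies in a split torus over $\R$. Its central coordinates are $O(1+|h(x)-v|)$, as one sees by applying the $\chi_\alpha$. Its root coordinates are $O(1+d(x))$, as one sees from the degrees of the root vectors in $\mathfrak s$.
\end{proof}

\begin{Lem}\label{generic}
Fix $V$, and let $\fp\mid p$ be a prime of $F_\alpha$ of degree one.
\begin{enumerate}
\item Let $U\subset V$ have primitive Pl\"ucker vector $w$. Unless $p$ divides a nonzero integer of size $(2\|w\|)^{O(1)}$ depending only on $U$, all but a proportion $O(1/p)$ of the $x\in\Omega_\fp$ satisfy $\|xw\|_p=p^{m_\alpha(U)}$.
\item Let $\xi$ be an integral linear form on $\mathbb G_a^q$ with a pole along $D_\alpha$. Unless $p$ divides a nonzero integer of size $(2\|\xi\|)^{O(1)}$ depending only on $\xi$, the mean of $e_p(u\xi(x))$ over $\Omega_\fp$ is $O(1/p)$ for all $u\in\Z_p^\times$.
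\end{enumerate}
\end{Lem}

\begin{proof}
The leading term of $gw$, or of $\xi(g)$, along $D_\alpha$ is a nonzero section of one of finitely many bundles. It depends linearly on $w$, or on $\xi$. Outside the stated primes it is nonzero modulo $\fp$, and then it vanishes on a proportion $O(1/p)$ of the residue discs. This gives (1). On any other disc $\xi=u'z^{-k}$, where $k\ge1$, $u'$ is a unit constant, and $z$ is a local coordinate ranging over $p\Z_p^\times$. The mean in (2) over that disc is $0$ for $k\ge2$ and $-1/(p-1)$ for $k=1$.
\end{proof}

\subsection{}\label{cells}
Let $\ell$ be a large parameter. Fix a Galois number field that splits $\tilde\bG$ and contains all $F_\alpha$. Call a prime \emph{split} if it splits completely in this field. For an integer $k\ge(\log\ell)^4$, consider the \emph{interval} of primes with $k\le(\log p)^2<k+1$. For $\alpha\in\cA$, the \emph{cell} $(\alpha,k)$ is the disjoint union of the tubes of $D_\alpha$ at the split primes of this interval. Its \emph{size} is $\sigma=\sqrt k$. By the prime ideal theorem with the classical error term, its measure is asymptotic to a constant times $1/k$. We normalize this measure to a probability, and regard a random element of the cell as an element of $\Xi$ with one prime. Any given prime occurs with probability $O(\sigma^2e^{-\sigma})$.

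A \emph{block} is a set of cells with distinct intervals, whose number is bounded independently of $\ell$. All statements assume that $\ell$ is large in terms of this bound. The \emph{vector} of a block is $s=\sum\sigma e_\alpha\in\R^\cA$, summed over its cells, and its \emph{size} is $B=|s|$. We always have $B\ll\ell$. A random element of a block is a product of independent random elements of its cells.

An element of a tube is \emph{special for $U$} if the equality in Lemma \ref{generic}(1) fails. If $\log\|w\|\ll\ell$, then a random element of a cell of size $\sigma$ is special for $U$ with probability at most $e^{-\sigma/3}$.

\section{Random lattices and the effective cone}\label{s-cone}

\subsection{Destabilizing subspaces}

\begin{Lem}\label{gap}
For each representation $V$ there is $C$ with the following property. Let $V'\subset V$ be any subspace, and let $y\in\Xi$ satisfy $|h(y)|\ll\ell$. Let $g$ be a random element of a block with vector $s$, whose intervals contain no prime of $y$. Suppose that all its cells have size at most $R/C$, and that $R,|\theta_0|\ll\ell$. Then, with probability at least $1-e^{-R/C}$, there are $\theta\in[\theta_0-R,\theta_0]$ and a subspace $U\subset V'$ maximizing $\deg_{gy}U-\theta\dim U$ such that
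$$\deg_{gy}U\le\deg_yU-\langle M_U,s\rangle+R .$$
\end{Lem}

\begin{proof}
Let $n=\dim V$. Among $n+1$ fixed, equally spaced points of $[\theta_0-R,\theta_0]$, choose $\theta$ at distance at least $R/2n$ from all Harder--Narasimhan slopes of $(V',\deg_{gy})$. Put $f(U')=\deg_{gy}U'-\theta\dim U'$, and let $U$ maximize $f$. A subspace of dimension different from $\dim U$ has $f\le f(U)-R/2n$. By \eqref{super}, the same holds for every $U'\ne U$. Since $f(U)\ge0$, the Pl\"ucker vector of $U$ has logarithmic size $O(\ell)$.

Suppose that the asserted inequality fails. By \eqref{lip}, the cells whose elements are special for $U$ have total size $\gg R$. Choose a subset $I$ of these cells with total size between $cR$ and $2cR$, where $c$ is small in terms of $V$. Deleting the factors in $I$ changes every degree by less than $R/5n$. So $U$ is still the unique maximizer after the deletion. In other words, $U$ is determined by $\theta$ and by the factors outside $I$.

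For fixed $\theta$ and $I$, the probability that all factors in $I$ are special for this subspace is therefore at most $e^{-cR/3}$. There are boundedly many pairs $(\theta,I)$, and $R\ge(\log\ell)^2$.
\end{proof}

Take $V'=V=\mathfrak s$, $y=1$ and $\theta_0=0$. We see that, with probability $1-o(1)$,
\begin{equation}\label{smoothdepth}
d(g)\le\max_{U\subset\mathfrak s}\bigl(-\langle M_U,s\rangle\bigr)+O(R).
\end{equation}

For semisimple $\bG$, the effective cone is determined in \cite[\S18]{TTT} by invariant theory. In general we can read it off from \eqref{smoothdepth}.

\begin{Prop}\label{polyhedral}
The cone $\Eff(X)$ is generated by the $D_\alpha$ and the finitely many $M_U$ with $U\subset\mathfrak s$.
\end{Prop}

\begin{proof}
Take $\cA=J$. Let $t\in\Pic(X)^\vee_\R$, with $|t|=1$, be nonnegative on these classes, and let $\eta>0$. Choose a block whose cells have size at most $\eta\ell$ and whose vector is within $\eta\ell$ of $\ell t$. By \eqref{smoothdepth}, it has an element $g$ with $d(g)\ll\eta\ell$. Lemma \ref{reduce}, with $v=\ell t$, gives $\gamma=\pi(\hat\gamma)^{-1}\in\bG(\Q)$ with $|h(\gamma)-\ell t|\ll\eta\ell$. Apply \eqref{below}, and let $\ell\to\infty$ and then $\eta\to0$. This shows that $t$ is nonnegative on every effective class.
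\end{proof}

Thus $a$ is a positive rational number, and $E=aL+K_X$ is the class of an effective $\Q$-divisor. Let $\cF$ be the smallest face of $\Eff(X)$ containing $E$. An effective class $M$ lies in $\cF$ if and only if $nE-M$ is $\Q$-effective for some $n$. The dual face
$$\cC=\{t\in\Eff(X)^\vee:\langle E,t\rangle=0\}$$
has dimension $b$.

\subsection{Rigid line bundles}\label{rigid}
From here to the end of Section \ref{s-rigid}, except in Proposition \ref{upper}, we assume that $L$ is rigid. The unique effective $\Q$-divisor in the class $E$ is then $\bG$-stable, hence supported on the boundary. Let $\cA$ be the set of $\alpha$ such that $D_\alpha$ is not among its components.

By rigidity, $\cA$ satisfies the assumption of \S\ref{cover}, the face $\cF$ is spanned by the $D_\alpha$ with $\alpha\notin\cA$, and $\cC$ spans $\cV$. Fix $s_0$ in the relative interior of $\cC$ with $|s_0|=1$. Its coordinates $s_{0,\alpha}$, $\alpha\in\cA$, are positive.

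\begin{Lem}\label{strict}
\begin{enumerate}
\item Every nonconstant regular function on $\bG$ has a pole along some $D_\alpha$ with $\alpha\in\cA$.
\item For each representation $V$ there is $c>0$ such that $\langle M_U,s_0\rangle\ge c$ for all subspaces $U\subset V$ that are not $\bG$-stable.
\end{enumerate}
\end{Lem}

\begin{proof}
A function with no such pole is a section of a multiple of $E$, which proves (1). If $\langle M_U,s_0\rangle=0$, then $M_U\in\cF$, and so $h^0(M_U)=1$. The coordinates of $gw$ are then proportional, and $U$ is stable. Since there are finitely many $M_U$, this proves (2).
\end{proof}

\section{Adelic Mixing}\label{s-mixing}

Let $\cY=\bG(\A)/\bG(\Q)$, with its left invariant measure. For bounded $\psi$ on $\cY$ put
$$\Pi\psi(y)=\int_{\bH'(\A)/\bH'(\Q)}\psi(y\pi(u))\,du,$$
where $du$ is a probability measure. This is a function on the abelian group $\cY^\ab=\bG(\A)/\pi(\bH'(\A))\bG(\Q)$.

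Consider blocks with $s_\alpha\ge s_{0,\alpha}B/2$ for all $\alpha\in\cA$. For an element $g$ of such a block, let $\bp$ be its tuple of primes and $\Z_\bp=\prod_{p\in\bp}\Z_p$. Put
$$T_g\psi(y)=\int_{\bH(\Z_\bp)}\psi(g\pi(k)y)\,dk .$$
For $y\in\bG_S$ put $\|y\|=\prod_{v\in S}\|y_v\|_v$. A statement holds for \emph{general} $g$ if it holds whenever the factors of $g$ reduce into certain fixed dense open subsets of the $D_\alpha$. This fails with probability $O(\sum e^{-\sigma})$, the sum being over the cells.

\begin{Thm}\label{mixing}
There are $c,C>0$ with the following properties.
\begin{enumerate}
\item The $\cK^S$-invariant functions in $C_c(\cY)$ have a uniformly dense subspace whose elements $\psi$ are Lipschitz under $\bG(\R)$, are invariant under a compact open subgroup of $\bG(\A_f)$, and satisfy
$$|T_g\psi(y)-\Pi\psi(gy)|\ll_\psi\|y\|^Ce^{-cB}$$
for all $y\in\bG_S$ and general $g$ (in a sense depending on $\psi$).
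\item If $\|y\|\le e^{cB}$ and $g$ is general, then $\int_{\bH(\Z_\bp)}\exp\bigl(c\,d(g\pi(k)y)\bigr)\,dk\ll1$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $\psi$ have the stated regularity, and put $f=T_g(\psi-\Pi\psi)$. Note that $T_g\Pi\psi(y)=\Pi\psi(gy)$. The function $f$ is bounded and Lipschitz uniformly in $g$. It is invariant under a compact open subgroup of volume $\gg_\psi1$, and the injectivity radius at $y$ is $\gg\|y\|^{-C}$. Hence
$$|f(y)|^{2+\dim\bG}\ll_\psi\|y\|^{C}\|f\|_2^2 .$$
Let $\cN$ be any closed subgroup of $g\pi(\bH(\Z_\bp))g^{-1}$, and let $P_\cN$ denote averaging over $\cN$. Then $\|f\|_2\le\|P_\cN(\psi-\Pi\psi)\|_2$. So it suffices to find $\cN$ for which this norm is $O_\psi(e^{-cB})$.

We use functions pulled back from a quotient $\bar\bG$ of $\bG$ by a normal unipotent $\Q$-subgroup. Let $\bar\bN$ be the unipotent radical of $\bar\bG$. There are three kinds.
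\begin{enumerate}
\item[(a)] $\psi(y)=\sum_{\gamma\in\bar\bG(\Q)/\bA(\Q)}\phi(y\gamma)$. Here $\bA$ is an abelian normal unipotent $\Q$-subgroup, $\phi$ is left $\cK^S$-invariant with compact support modulo $\bA(\Q)$, and $\phi(yu)=\phi(y)e(\zeta(u))$ for $u\in\bA(\A)$, where the rational linear form $\zeta$ is not $\bar\bG$-invariant.
\item[(b)] $\bar\bN$ is a Heisenberg group whose centre $\bA$ is central in $\bar\bG$ and acts on $\psi$ by a nontrivial character. Moreover $\bar\bG$ acts nontrivially on $\bar\bN/\bA$.
\item[(c)] The derived group of $\bar\bG$ is semisimple.
\end{enumerate}

These span a dense subspace, by induction on $\dim\bar\bG$. Indeed, if $\bar\bN\ne1$, let $\bA$ be a maximal abelian normal unipotent $\Q$-subgroup. Write $\psi$ as a sum over $\bar\bG(\Q)/\bA(\Q)$, and apply Fej\'er's theorem on $\bA(\A)/\bA(\Q)$ to reduce to a single frequency $\zeta$. If $\zeta$ is not invariant, we are in case (a). If it is invariant and has nontrivial kernel, then $\psi$ comes from a smaller quotient. Otherwise $\bA$ is one-dimensional and central, and by maximality it is the centre of $\bar\bN$. The intersection of $[\bar\bN,\bar\bN]$ with the second centre of $\bar\bN$ is abelian and normal, so it lies in $\bA$. This forces $[\bar\bN,\bar\bN]\subset\bA$. If $\bar\bN=\bA$, we are in case (c). If not, we are in case (b), because maximality forbids a $\bar\bG$-stable line in $\bar\bN/\bA$.

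\emph{Case} (a). Here $\Pi\psi=0$. Let $W$ be the quotient of $\bA$ dual to the span of $\bar\bG\zeta$. By Lemma \ref{strict}(1), the action on $W$ has a pole along some $D_\alpha$ with $\alpha\in\cA$. So, for general $g$, we have $gW(\Z_p)\not\subset W(\Z_p)$ at each $p\in\bp$ belonging to a cell of $D_\alpha$. Take $\cN=g\bA(\Z_\bp)g^{-1}$.

On the support of $\phi$ we have $y_p\in k_p\bA(\Q_p)$ with $k_p\in\bar\bG(\Z_p)$. The operator $P_\cN$ multiplies $\phi$ by the indicator of the event that $k_p\zeta$ is integral on $gW(\Z_p)$ for all $p\in\bp$. At the primes just described, this confines $k_p$ modulo $p$ to a hypersurface of bounded degree. Hence
$$\|P_\cN\psi\|_2^2\ll_\psi\|P_\cN\psi\|_1\ll_\psi e^{-s_\alpha}.$$

\emph{Case} (b). Again $\Pi\psi=0$. Suppose that $u\in\bar\bN(\Q_\bp)$ is not integral modulo $\bA$. Then its commutator with some element of $\bar\bN(\Z_\bp)$ acts on $\psi$ by a scalar other than $1$, so $\langle u\psi,\psi\rangle=0$. Choose $\alpha$ as before for $W=\bar\bN/\bA$, and take $\cN=g\bar\bN(\Z_\bp)g^{-1}$. The elements of $\cN$ that are integral modulo $\bA$ form a subgroup of index $\gg e^{s_\alpha}$. So $\|P_\cN\psi\|_2^2\ll e^{-s_\alpha}\|\psi\|_2^2$.

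\emph{Case} (c). Let $\bS_i$ be the $\Q$-simple factors of $\bS$. The function $\psi-\Pi\psi$ is an orthogonal sum of functions $\psi_i$ having mean zero on each $\bS_i(\A)$-orbit. We apply to each orbit the uniform bound on the local components of $L^2_0(\bS_i(\A)/\bS_i(\Q))$ proved in \cite{COU,Cl} (see \cite[\S3]{GMO}). It gives $c>0$ such that
$$|\langle u\psi_i,\psi_i\rangle|\le\|\psi_i\|_2^2\prod_{p:\,u_p\notin\bS_i(\Z_p)}p^{-c}\qquad(u\in\bS_i(\Q_\bp)).$$
The action of $\bG$ on the Lie algebra of $\bS_i$ has a pole along some $D_\alpha$ with $\alpha\in\cA$. At the corresponding primes a general $g$ moves the hyperspecial vertex, so $\bS_i(\Z_p)$ meets $g\bS_i(\Z_p)g^{-1}$ in a subgroup of index at least $p$. Averaging over $\cN=g\bS_i(\Z_\bp)g^{-1}$ gives $\|P_\cN\psi_i\|_2^2\ll e^{-cs_\alpha}\|\psi_i\|_2^2$. This proves (1).

For (2), apply case (c) on $\bG/R(\bG)$ to $\psi_u=\min(1,\max(0,d-u))$. The bounds are uniform in $u\ge0$, and $\Pi\psi_u\ll e^{-cu}$ by reduction theory. After decreasing $c$, the set of $k$ with $d(g\pi(k)y)>u$ thus has measure $O(e^{-cu}+e^{-cB})$. Since $d(g\pi(k)y)\ll B$ for all $k$, assertion (2) follows with a smaller $c$.
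\end{proof}

\section{Volume asymptotics}\label{s-volume}

\subsection{Characters}
Let $\mathfrak a=\operatorname{Hom}(X^*_\Q(\bG),\R)$, and define $\lambda:\bG(\A)\to\mathfrak a$ by $\lambda(x)(\chi)=-\log|\chi(x)|$. On $\Xi$ we have $\lambda=\lambda_0\circ h$, where $\lambda_0:\R^\cA\to\mathfrak a$ is linear and surjective with kernel $\cV$. Let $\cX_S$ be the finite group of characters of $\bG(\A)$ that are trivial on $\cK^S\pi(\bH(\A))\bG(\Q)$. The next lemma is valid also for $\cA=J$; compare \cite{CT2} and \cite[\S3]{TTT}.

\begin{Lem}\label{volume}
\begin{enumerate}
\item The set $\{x\in\Xi:|h(x)-t|\le1\}$ has measure $O(1)$, uniformly in $t\in\R^\cA$. If $\min t_\alpha\ge2\sigma\ge2$, the subset of those $x$ with no prime below $e^\sigma$ has measure $O(\sigma^{-\#\cA})$.
\item Let $\chi$ be a unitary character of $\cY^\ab$ that is trivial on $\cK^S$, and let $F\in C_c(\R^\cA)$. There is $\rho_S>0$ such that, as $\min t_\alpha\to\infty$, the integral $\int_\Xi\chi(x)F(h(x)-t)\,d\omega$ tends to $\rho_S\int F$ if $\chi\in\cX_S$. It tends to $0$ unless $\chi$ is the product of an element of $\cX_S$ and a character factoring through $\lambda$.
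\end{enumerate}
\end{Lem}

\begin{proof}
The character $\chi\circ\pi$ is a product of Hecke characters $\psi_\alpha$ of the $F_\alpha$ and an additive character $e(\xi)$. On $\Omega_\fp$ we have $\chi(x)=\psi_\alpha(\fp)e_p(\xi(x))$. Define a measure $\zeta_\alpha$ on the $\alpha$-th coordinate axis. If $\xi$ has a pole along $D_\alpha$, let it be the unit mass at $0$. Otherwise let it have mass $\psi_\alpha(\mathfrak n)/N\mathfrak n$ at $\log N\mathfrak n$ for each ideal $\mathfrak n$ of $F_\alpha$ prime to $S$.

Compare Euler factors, using \eqref{local} and Lemma \ref{generic}(2). This shows that $h_*(\chi\omega)$ is the convolution of the $\zeta_\alpha$ with a measure $\vartheta$ satisfying $\int e^{c|u|}d|\vartheta|(u)<\infty$. The same holds, uniformly, after the primes below $e^\sigma$ are deleted. Now (1) follows from the count of ideals and the upper bound sieve.

By Hecke's theorem, the translates of $\zeta_\alpha$ tend to zero unless $\xi$ is regular along $D_\alpha$ and $\psi_\alpha$ is of the form $|\cdot|^{i\tau_\alpha}$. Suppose that this exception occurs for all $\alpha\in\cA$. Then $\xi=0$ by Lemma \ref{strict}(1), and $\tau\perp\cV$ because $\chi\circ\pi$ is trivial on $z(\cV)$. So $\chi$ has the stated form. Finally, if $\chi\in\cX_S$, then $\chi=1$ on $\Xi$. The translates of each $\zeta_\alpha$ then tend to a positive multiple of Lebesgue measure, and $\vartheta$ has positive total mass.
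\end{proof}

\subsection{Counting in boxes}
Write $h^S=\sum_{p\notin S}h_p$, and let $\bG(\Q)_Y$ be the set of $\gamma\in\bG(\Q)$ lying in $Y(\Z_p)$ for all $p\notin S$. For $\varphi\in C_c(\bG_S)$, $F\in C_c(\R^\cA)$ and $t\in\cV$, put
$$N_t(\varphi,F)=\sum_{\gamma\in\bG(\Q)_Y}\varphi(\gamma)\,e^{-\langle\kappa,h^S(\gamma)\rangle}F(h^S(\gamma)-t).$$
Let $\varphi^*$ be the function for which $\varphi^*dg$ is the image of $\varphi\,dg$ under inversion. Put $\psi_\varphi(y)=\sum_{\gamma\in\bG(\Q)}(\varphi^*\otimes1_{\cK^S})(y\gamma)$. Unfolding, together with the product formula for the modular character, gives
\begin{equation}\label{unfold}
N_t(\varphi,F)=\int_\Xi\psi_\varphi(x)F(h(x)-t)\,d\omega(x).
\end{equation}
Every $\cK^S$-invariant function in $C_c(\cY)$ is of the form $\psi_\varphi$.

Normalize the measure on $\mathfrak a$ by the lattice dual to $X^*_\Q(\bG)$. This determines measures on the fibres of $\lambda_0$ and on $\ker\lambda$. Let $F^\flat\in C_c(\mathfrak a)$ be the integral of $F$ along the fibres of $\lambda_0$, and let $\tau_\bG$ be the volume of $\ker\lambda/\bG(\Q)$. The group $\cY^\ab$ is the product of a compact group and $\mathfrak a$, and we can take the second factor inside the image of $\bH(\R)$. Approximate $\Pi\psi_\varphi$ uniformly by finite Fourier sums on the compact factor, and apply Lemma \ref{volume}. As $\min t_\alpha\to\infty$ with $t\in\cV$, we obtain
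\begin{equation}\label{mainterm}
\int_\Xi\Pi\psi_\varphi(x)F(h(x)-t)\,d\omega\longrightarrow\frac{\rho_S}{\tau_\bG}\sum_{\chi\in\cX_S}\int_{\bG_S}\varphi(g)\chi(g)F^\flat(-\lambda(g))\,dg .
\end{equation}

\subsection{Upper bounds}

\begin{Prop}\label{upper}
Let $L$ be any big line bundle.
\begin{enumerate}
\item For $t\in\R^J$, the number of $\gamma\in\bG(\Q)$ with $|h(\gamma)-t|\le1$ is $O(e^{\langle\kappa,t\rangle})$. The implied constant becomes arbitrarily small if we omit the $\gamma$ lying in a large compact subset of $\bG_S$.
\item We have $N(T)\ll T^a(\log T)^{b-1}$. For $R\ge0$, the points with $\langle E,h(\gamma)\rangle\ge R$ contribute $O(e^{-R/2}T^a(\log T)^{b-1})$.
\end{enumerate}
\end{Prop}

\begin{proof}
For a small neighbourhood $W$ of $1$ in $\bG(\A)$, the sets $W\gamma$ are disjoint and have equal volume, and $h$ varies by $O(1)$ on each. The measure $\prod_{v\in S}e^{-\langle\kappa,h_v\rangle}dg_v$ is finite. So (1) follows from Lemma \ref{volume}(1) with $\cA=J$.

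By \eqref{below} and Proposition \ref{polyhedral}, $h(\gamma)$ lies within bounded distance of $\Eff(X)^\vee$. If $\langle E,h(\gamma)\rangle=r+O(1)$ with $r\ge0$, then $h(\gamma)$ is within $O(1+r)$ of $\cC$. If also $\log\He(\gamma)=u+O(1)$, then $h(\gamma)$ lies in one of $O((1+r)^C(1+u)^{b-1})$ unit boxes. By (1), each box contains $O(e^{au-r})$ points. Summing over $r$ and $u$ gives (2).
\end{proof}

\section{Equidistribution of frames}\label{s-frames}

Fix $j$ such that, for $g$ in any tube at $p$ and $k\in\bH(\Z_p)$, the coset $\cK_pg\pi(k)$ depends only on $k$ modulo $p^j$. For a random variable $k$ in a finite group $\Gamma$, the \emph{deficiency} is
$$\df(k)=\log|\Gamma|-\Ent(k),$$
where $\Ent$ is Shannon entropy. Conditional deficiency is defined in the same way. It increases under further conditioning.

\subsection{An entropy inequality in finite groups}
Let $p$ be a large split prime, and put $\Gamma=\bH(\Z/p^j)$ and $\Gamma'=\bH'(\Z/p^j)$. Then $\Gamma'=[\Gamma,\Gamma]$ and $\Gamma/\Gamma'=\bH^\ab(\Z/p^j)$. Let $\cO\subset\Q[\bG]$ be a sufficiently large finite-dimensional subspace stable under left and right translations. A \emph{hypersurface} in $\Gamma$ is the zero set of a nonzero element of the reduction of $\cO$ modulo $p$.

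\begin{Prop}\label{finite}
For each $c_0>0$ there are $\eta,c>0$ and $1<\varrho<2$ with the following property. Let $k,\delta$ be random variables in $\Gamma$, not necessarily independent. Suppose that the law $\nu$ of $\delta$ gives mass at most $p^{-c_0}$ to every hypersurface. Suppose also that its image in $\Gamma/\Gamma'$ is at most $e^u$ times the uniform law, where $e^u\le p^\eta$. Then
$$\tfrac1\varrho\df(k)+\tfrac12\df(k\delta)\le\df(k\mid\delta)+u+p^{-c}.$$
\end{Prop}

We use two results from additive combinatorics.
\begin{itemize}
\item \cite{BG}, \cite[\S1.4]{Ta}. Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_{\ell^2}\ge Q^{-1}\|\nu\|_{\ell^2}$, where $Q\ge2$. Then there is a $Q^{O(1)}$-approximate subgroup $\sA$, with $|\sA|\le Q^{O(1)}\|\nu\|_{\ell^2}^{-2}$, some translate of which has mass at least $Q^{-O(1)}$.
\item \cite{EMPS}. Let $\sA\subset\GL_n(\F_p)$ be symmetric with $|\sA^3|\le Q|\sA|$. Then there are subgroups $\Gamma_1\trianglelefteq\Gamma_0\trianglelefteq\langle\sA\rangle$ such that $\sA$ is covered by $Q^{O_n(1)}$ cosets of $\Gamma_0$, the group $\Gamma_0/\Gamma_1$ is nilpotent, and $\Gamma_1\subset\sA^{O_n(1)}$.
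\end{itemize}

\begin{proof}[\bf Proof of Proposition \ref{finite}]
\emph{Step 1: the structure of $\Gamma$.}
Let $P$ be the kernel of $\Gamma'\to\bS(\F_p)$. It has a filtration of bounded length by normal subgroups of $\Gamma$, whose quotients $W$ are irreducible subquotients of the adjoint representation of $\bH$ over $\F_p$. If $W$ is a trivial representation, we call it \emph{central}; it has order $p$. Otherwise, for nonzero $w\in W$ and $\zeta\in W^*$, the function $g\mapsto\zeta(gw)$ is nonconstant and of bounded degree. Weil's bound gives
\begin{equation}\label{weil}
\EE_{g\in\Gamma}\exp(2\pi i\zeta(gw)/p)\ll p^{-1/2}.
\end{equation}
By Parseval's identity, the nonzero orbits in $W$ and $W^*$ have $\gg p$ elements.

Every irreducible representation of $\Gamma$ of dimension greater than one has dimension $\gg p$. This is classical if the representation is trivial on $P$. If not, consider the last layer $W$ on which it is nontrivial. When $W$ is not central, use the size of the orbits in $W^*$. When $W$ is central, it acts by scalars of order $p$ and determinant one, so $p$ divides the dimension.

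Since $|\Gamma|\le p^{O(1)}$, Fourier analysis gives two standard consequences in any quotient $\bar\Gamma$ of $\Gamma$.
\begin{enumerate}
\item[(i)] A product of a suitable bounded number of independent random commutators has law at most twice the uniform law on $\bar\Gamma'$, and takes every value in $\bar\Gamma'$.
\item[(ii)] A bounded power of any symmetric set of density at least $p^{-1/2}$ contains $\bar\Gamma'$.
\end{enumerate}

\emph{Step 2: generation.}
A set $\sA$ contained in no hypersurface generates a group containing $\Gamma'$. Indeed, by Nori's theorems \cite[Theorems B and C]{No}, a proper subgroup of $\bH'(\F_p)$ lies in a proper algebraic subgroup of bounded degree. The pairs whose commutator lies in such a subgroup form a proper subvariety of $\bG\times\bG$ of bounded degree. If $\cO$ is large enough, the commutators of elements of $\sA$ therefore generate $\bH'(\F_p)$ modulo $p$. They then generate $\Gamma'$. For the $p$-th power of any lift of $\exp Z$, with $Z$ nilpotent, is $1+pZ$ modulo $p^2$, and nilpotent elements span the Lie algebra of $\bH'$.

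\emph{Step 3: approximate subgroups.}
Call a subset of a finite group \emph{dense} if its density is at least $p^{-O(\eta)}$. Let $\sA\subset\Gamma$ be a $p^{O(\eta)}$-approximate subgroup which is dense in $\Gamma/\Gamma'$ and cannot be covered by $p^{c_0/2}$ hypersurfaces. We claim that $\sA$ is dense in $\Gamma$ if $\eta$ is small. It suffices to prove this for a bounded power of $\sA$.

Apply \cite{EMPS} to the image of $\sA$ in the reductive quotient of $\bH$ over $\F_p$. By Step 2, $\Gamma_0$ is normalized by $\bS(\F_p)$. So it contains or centralizes each quasisimple factor. If it centralized one, its cosets would lie in hypersurfaces, which is excluded. Hence $\Gamma_0$ contains the perfect group $\bS(\F_p)$, and so does $\Gamma_1$. Taking commutators and using (i), we find that $\sA^{O(1)}$ contains $\Gamma'$ modulo $P$. Thus $\sA$ is dense in $\Gamma/P$.

We now descend the filtration of $P$. Let $W$ be the bottom layer of a quotient $\bar\Gamma$, and suppose that $\sA$ is dense in $\bar\Gamma/W$. If $W$ is central, commutators in $\bar\Gamma$ depend only on classes modulo $W$. By (i), $\sA^{O(1)}\cap\bar\Gamma'$ is then dense in $\bar\Gamma'$, and so $\sA$ is dense in $\bar\Gamma$.

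Suppose that $W$ is not central. By (ii), $\sA^n$ contains $\bar\Gamma'$ modulo $W$ for some bounded $n\ge4$. Assume that $\sA^{4n}\cap W$ is trivial. Then $\sA^n\cap\bar\Gamma'$ is a subgroup meeting $W$ trivially. It is normalized by $\sA$ and contains the commutators of elements of $\sA$. So $W$, which lies in $\langle\sA\rangle$ by Step 2, is central in $\langle\sA\rangle$. This is impossible, since $\langle\sA\rangle$ has index $p^{O(\eta)}$ and the orbits in $W$ have $\gg p$ elements.

Hence there is $w\ne0$ in $\sA^{4n}\cap W$. Let $g_1,g_2$ be independent and uniform in the image of $\sA$ in $\bar\Gamma/W$. Apply the Cauchy--Schwarz inequality in $g_1$, extend $g_1$ to the whole group, and use \eqref{weil}. This bounds the square of each nontrivial Fourier coefficient of the law of $g_1g_2w$ by $p^{O(\eta)-1/2}$. A bounded number of summands of this form therefore cover $W$. So $W\subset\sA^{O(1)}$, and the claim follows.

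\emph{Step 4: conclusion.}
The convolution powers of $\nu*\check\nu$ satisfy both hypotheses on $\nu$. By Step 3 and the first quoted result, each squaring divides the $\ell^2$-norm by $p^\eta$, until the squared norm is at most $p^{O(\eta)}/|\Gamma|$. This takes boundedly many squarings. By Step 1 and Parseval's identity, $\nu$ therefore acts with norm at most $p^{-2c}$ in every irreducible representation of dimension greater than one. Using norms for the uniform probability measure, and taking $\varrho$ close to $2$, we get
$$\|f*\nu\|_2\le e^u\|f\|_1+p^{-2c}\|f\|_2\le(e^u+p^{-c})\|f\|_\varrho .$$
Let $f_1^\varrho$ and $f_2^2$ be the densities of the laws of $k$ and $k\delta$. Then $f_1(k)f_2(k\delta)$ has mean at most $e^u+p^{-c}$ under the product of the uniform law and $\nu$. The relative entropy of the true law of $(k,\delta)$ with respect to this product is $\df(k\mid\delta)$. The variational inequality for relative entropy now bounds $\EE\log(f_1(k)f_2(k\delta))$ as asserted.
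\end{proof}

\subsection{Ladders}
We fix a large constant $C_0$, specified in Section \ref{s-rigid}, and then a small $\e>0$. In estimates of the form $\ll\e B$, the implied constants do not depend on $\e$. Other implied constants may. Let $t\in\cV$ and $\ell=|t|$.

\begin{Def}\label{ladder}
An \emph{$A$-ladder} is a random element $x=u_0g_1u_1\cdots g_{i_*}u_{i_*}$ of $\Xi$ whose factors are independent and have disjoint sets of primes. Each $g_i$ is a random element of a block, with vector $s_i$ and size $B_i$, whose intervals contain no other prime of $x$. We require that, surely,
\begin{enumerate}
\item $|h(x)-t|\ll1$, $\ |s_i-B_is_0|\le\e B_i$, and $|h(u_ig_{i+1}\cdots u_{i_*})|\le\e B_i$;
\item each cell of $g_i$ has size at most $\e^2B_i$;
\item $B_1\ge\ell/A$, $\ B_i/B_{i+1}\le A2^{i^{1/10}}$, and $(\log\ell)^3\le B_{i_*}\le\exp((\log\ell)^{1/5})$.
\end{enumerate}
We call $g_i$ \emph{short} if each of its cells has size at least $\e^6B_i$.
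\end{Def}

Put $y_i=u_0g_1\cdots u_{i-1}$, and let $\cG_i$ be the event that $d(y_n)\le C_0\e B_n$ for all $n\le i$.

Fix $i$, and put $x'=y_iu_i$, so that $y_{i+1}=g_ix'$. The event $\cG_i$ depends only on $x'$. On this event $d(x')\ll\e B_i$ by \eqref{lip}, and $|h(x')-v|\ll\e B_i$ for $v=t-B_is_0$. Choose $\hat\gamma(x')$ by Lemma \ref{reduce} with this $v$. For a prime $p$ in an interval of $g_i$, the \emph{frame} of $x'$ is
$$k_p=\hat\gamma(x')\bmod p^j\ \in\ \bH(\Z/p^j).$$

\subsection{Resampling one block}
Let $n<i$ be such that $B=B_n$ is sufficiently large compared with $B_i$. Fix a value $x'=g'y$ in $\cG_i$, where $g'$ is the value of $g_n$. Let $g$ be a new random element of the $n$-th block. When $gy\in\cG_i$, put
$$\delta=\hat\gamma(x')^{-1}\hat\gamma(gy)\in\bH(\Q).$$
Replacing $x'$ by $gy$ multiplies every frame on the right by $\delta$. For $p\notin S$ we have $\delta\in\bH(\Z_p)\hat g'_p\hat g_p^{-1}\bH(\Z_p)$. At the finite places of $S$ the element $\delta$ is bounded, and $\log\|\delta\|_\infty\ll B_i$. In particular $\delta$ has height $e^{O(B)}$.

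\begin{Lem}\label{steps}
\begin{enumerate}
\item For every nonzero $f\in\cO$,
$$\PP\bigl(gy\in\cG_i,\ f(\pi(\delta))=0\bigr)\le e^{-\e B/C}.$$
\item Let $Q\le e^{B/C}$ be a product of $j$-th powers of distinct primes from the intervals of $g_i$. For each class $\beta\in\bH^\ab(\Z/Q)$,
$$\PP\bigl(gy\in\cG_i,\ \delta\text{ has class }\beta\bigr)\le e^{O(B_i)}/|\bH^\ab(\Z/Q)|.$$
\end{enumerate}
\end{Lem}

\begin{proof}
(1) After translating $f$, the equation becomes $f(\gamma)=0$ with $\gamma=\pi(\hat\gamma(gy))$. Let $V=\cO^*$, let $w_0\in V$ be evaluation at $1$, and let $V'$ be the annihilator of $f$. The equation says that $\gamma w_0\in V'$. The line through $\gamma w_0$ has $\deg_{gy}\ge-O(B_i)>-\e B$.

Apply Lemma \ref{gap} with $R=\e B$ and $\theta_0=-R$, and suppose that its conclusion holds. By \eqref{super}, the maximizer $U$ contains $\gamma w_0$. If $U$ were $\bG$-stable, $f$ would vanish identically. So $\langle M_U,s_n\rangle\ge cB$ by Lemma \ref{strict}(2), with $c$ independent of $\e$. On the other hand $d(y)+\dist(h(y),\cV)\ll\e B$, because $\cG_n$ holds. Hence $\deg_yU\ll\e B$ by Lemma \ref{reduce}. We obtain
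$$-2\e B\dim V\le\deg_{gy}U\le O(\e B)-cB,$$
which is false for small $\e$.

(2) Let $\fq_\alpha$ and $\fq'_\alpha$ be the ideals of $F_\alpha$ along which $g$ and $g'$ meet $D_\alpha$. The number $\chi_\alpha(\delta)^{-1}$ generates $\fq_\alpha/\fq'_\alpha$ away from $S$, and so it determines $\fq_\alpha$. It lies in a fixed multiple of the ideal $(\fq'_\alpha)^{-1}$, and its conjugates have size $e^{O(B_i)}$. Ideal lattices have bounded shape. So at most $e^{O(B_i)}N\fq'_\alpha\,Q^{-[F_\alpha:\Q]}$ such numbers lie in a given class modulo $Q$. The $\fq_\alpha$ are independent, and each value has probability at most $\ell^{O(1)}/N\fq'_\alpha\le e^{B_i}/N\fq'_\alpha$. This gives the bound for the toric part of $\beta$.

Now condition on all the $\fq_\alpha$, and let $g^+\in\A^q$ be the image of $g$. The additive part of the condition places $g^+$, modulo $\Q^q$, in a fixed translate of an adelic box. The box has real sides $e^{O(B_i)}$, and its finite part is a fixed multiple of $Q\hat\Z^q$. Majorize it and apply Poisson summation. The probability is then at most
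$$e^{O(B_i)}Q^{-q}\sum_{\xi\in\Z^q,\ \|\xi\|\le Q}\bigl|\EE\,e(\xi(g^+)/Q)\bigr| .$$
A nonz $\xi$ in this sum has a pole along some $D_\alpha$ with $\alpha\in\cA$. Apply Lemma \ref{generic}(2) at the primes of $\fq_\alpha$. The exceptional primes have product $Q^{O(1)}$. So the term is $O(Q^{O(1)}e^{-cB})$, and the sum is bounded when $C$ is large.
\end{proof}

\subsection{The entropy argument}
Let $\bp$ be the tuple of primes of $g_i$, which is independent of $x'$, and let $k_\bp=(k_p)_{p\in\bp}$. Entropies below are computed given $\cG_i$, and conditionally on $\bp$ and on all auxiliary random primes.

\begin{Prop}\label{frames}
There is $c>0$ with the following property. Suppose that $i$ is large in terms of $A$, that $g_i$ is short, and that $\PP(\cG_i)\ge1/2$. Then every function $\Theta$ of $x'$ with $e^{O(B_i)}$ values satisfies
$$\df(k_\bp\mid\Theta)\ll B_i\exp(-ci^{1/3}).$$
\end{Prop}

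\begin{proof}
Put $m=\lfloor i^{1/3}\rfloor$ and $\Lambda=2^m$. Fix one cell of $g_i$, and let $p$ be a new random prime from it. Note that $\log p\asymp B_i$. Let $\bp^{(1)},\bp^{(2)},\dots$ be independent copies of $\bp$, and let $Z_r$ be the list of frames of $x'$ at the first $r$ copies. The function
$$\Delta(r)=\df(k_p\mid Z_r)$$
is nondecreasing and is $O(B_i)$.

Let $\Theta'$ be any variable such that $(x',\Theta')$ is independent of these primes. The mutual informations of $\Theta'$ and $k_{\bp^{(l+1)}}$ given $Z_l$ have sum at most $\Ent(\Theta')$. Choose $l\in[r,r')$ for which this information is least. Since $p$ has the law of a coordinate of $\bp^{(l+1)}$, we get
\begin{equation}\label{pin}
\df(k_p\mid Z_r,\Theta')\le\Delta(r')+\Ent(\Theta')/(r'-r).
\end{equation}
By the chain rule, $\df(k_\bp\mid\Theta)$ is at most the sum of $\df(k_p\mid Z_1,\Theta)$ over the at most $\e^{-6}$ cells. By \eqref{pin}, it suffices to show that $\Delta(\Lambda)\ll B_ie^{-cm}$. This follows by iterating the inequality
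\begin{equation}\label{recursion}
(\tfrac1\varrho+\tfrac12)\,\Delta(r)\le\Delta(\Lambda^3r)+O(B_i\Lambda^{-1/4}),\qquad r=\Lambda^{3l+1},\ \ 0\le l<m,
\end{equation}
since $\frac1\varrho+\frac12>1$.

We prove \eqref{recursion}. By Definition \ref{ladder}, the ratios $B_n/B_{n+1}$ with $n<i$ lie between $2$ and $\Lambda$. So there is $n<i$ with $\Lambda rB_i\le B_n\le\Lambda^2rB_i$. Put $B=B_n$, and write $x'=g'y$ as above. Given $y$, let $x''$ be an independent sample from the law of $x'$ conditioned on $y$ and $\cG_i$. Then $x''$ has the same law as $x'$, and its frame at $p$ is $k_p\delta$.

Call $y$ \emph{good} if $\PP(\cG_i\mid y)\ge e^{-B_i}$. This fails with probability at most $2e^{-B_i}$. Let $Z$ consist of the indicator of goodness and the two lists $Z_r$, for $x'$ and for $x''$. It takes $e^{O(rB_i)}$ values. We have
\begin{equation}\label{three}
\begin{gathered}
\df(k_p\mid Z)\ge\Delta(r),\qquad\df(k_p\delta\mid Z)\ge\Delta(r),\\
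\df(k_p\mid Z,\delta)\le\Delta(\Lambda^3r)+O(B_i/\Lambda).
\end{gathered}
\end{equation}
The last bound is \eqref{pin}. Indeed, $\delta$ and the first list determine the second, and $\Ent(\delta)\ll B$.

Outside an event of probability $O(e^{-B_i})$, the element $y$ is good and the value of $Z$ has probability at least $e^{-O(rB_i)}$. Fix such a value. Given it, the bounds of Lemma \ref{steps} hold for $\delta$ with an extra factor $e^{O(rB_i)}$. Let $\nu_p$ be the resulting law of $\delta$ modulo $p^j$. We check the hypotheses of Proposition \ref{finite} for most $p$.

Take $n_0=\dim\cO$ independent copies of $\delta$, and evaluate a basis of $\cO$ at them. By Lemma \ref{steps}(1), the determinant is nonzero with probability $1-O(e^{-\e B/2C})$. It has height $e^{O(B)}$, so in that case at most $O(\ell)$ primes divide it. It vanishes modulo $p$ whenever all the copies lie on one hypersurface. By Markov's inequality, $\nu_p$ gives mass at most $p^{-1/7n_0}$ to every hypersurface, except for a set of $p$ of probability $O(e^{-cB_i})$.

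Next take $r'\asymp B/B_i$ independent copies of $p$, few enough for Lemma \ref{steps}(2) to apply. They are distinct with probability $1-O(e^{-cB_i})$. When they are, the joint deficiency of $\delta$ in the corresponding groups $\bH^\ab(\Z/p^j)$ is $O(rB_i)$. Deficiency is superadditive. So the image of $\nu_p$ in $\Gamma/\Gamma'$ has mean deficiency $O(rB_i/r')=O(B_i/\Lambda)$.

Put $u=B_i\Lambda^{-1/4}$. For a law of deficiency $D$, the absolute value of the logarithm of its density has mean at most $D+\sqrt{2D}$, by Pinsker's inequality. Hence the classes in $\Gamma/\Gamma'$ where the density exceeds $e^u$ have mean mass $O(\Lambda^{-1/4})$.

Discard these classes, the pairs $(Z,p)$ for which they carry more than half of the mass, and the exceptional values of $Z$ and $p$ above. The discarded event is determined by $(Z,p,\delta)$ and has probability $O(\Lambda^{-1/4})$. On it, bound the deficiencies by $O(B_i)$. On its complement, apply Proposition \ref{finite} conditionally on $(Z,p)$, with $c_0=1/8n_0$. Renormalizing the law of $\delta$ increases $u$ by $O(\Lambda^{-1/4})$ on average. We obtain
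$$\tfrac1\varrho\df(k_p\mid Z)+\tfrac12\df(k_p\delta\mid Z)\le\df(k_p\mid Z,\delta)+O(B_i\Lambda^{-1/4}).$$
Together with \eqref{three}, this gives \eqref{recursion}.
\end{proof}

\section{Equidistribution for rigid cases}\label{s-rigid}

Fix a compact set $\Sigma$ of unit vectors in the relative interior of $\cC$. In this section $t/\ell\in\Sigma$, and $o(1)$ is uniform as $\ell\to\infty$.

\subsection{Descending a ladder}

\begin{Prop}\label{descent}
Let $0<\eta<1/4$, and let $i_1$ be large in terms of $A$ and $\eta$. Let $x$ be an $A$-ladder such that $\PP(\cG_{i_1})\ge1-\eta$ and $g_i$ is short for all $i\ge i_1$. Then, for each $\cK^S$-invariant $\psi\in C_c(\cY)$,
$$|\EE\,\psi(x)-\EE\,\Pi\psi(x)|\le4\eta\|\psi\|_\infty+o(1).$$
\end{Prop}

\begin{proof}
We may assume that $\psi$ is as in Theorem \ref{mixing}(1). Let $i\ge i_1$, and suppose that $\PP(\cG_i)\ge1/2$. On $\cG_i$, the point $\pi(\hat\gamma(x'))\in\bG_S$ has logarithmic norm $\ll\e B_i$, and it is bounded at the finite places of $S$. Partition the possible region into $e^{O(B_i)}$ pieces. Each piece is to lie in the translate, by a point $y_\Theta$ of it, of the product of a real ball of radius $e^{-B_i}$ and a small open subgroup. Let $\Theta$ be the piece containing our point.

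Multiplying $y_{i+1}=g_ix'$ on the right by $\pi(\hat\gamma(x'))$, we find
\begin{align*}
d(y_{i+1})&=d(g_i\pi(k_\bp)y_\Theta)+O(1),\\
\psi(y_{i+1})&=\psi(g_i\pi(k_\bp)y_\Theta)+O(e^{-B_i}).
\end{align*}
Given $\bp$, the element $g_i$ is independent of $(k_\bp,\Theta)$. Theorem \ref{mixing}(2), the variational inequality for relative entropy, and Proposition \ref{frames} now give
$$\EE\bigl(d(y_{i+1})\mid\cG_i\bigr)\ll1+B_i\exp(-ci^{1/3}).$$
The elements $g_i$ that are not general contribute $O(1)$ here, since the depth is always $O(B_i)$. For $i<i_*$, Markov's inequality gives
$$\PP(\cG_i\setminus\cG_{i+1})\ll B_{i+1}^{-1}+A2^{i^{1/10}}\exp(-ci^{1/3}).$$
The sum of these bounds over $i\ge i_1$ is at most $\eta$. By induction, $\PP(\cG_{i_*})\ge1-2\eta$.

Now take $i=i_*$, so that $y_{i+1}=x$. Definition \ref{ladder}(3) gives $i_*^{11/10}\gg\log\ell$, and so $\df(k_\bp\mid\Theta)=o(1)$. By Pinsker's inequality we may replace $k_\bp$ by an independent uniform element. Thus, conditionally on $\cG_{i_*}$,
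$$\EE\,\psi(x)=\EE\,T_{g_i}\psi(y_\Theta)+o(1)=\EE\,\Pi\psi(g_iy_\Theta)+o(1)=\EE\,\Pi\psi(x)+o(1).$$
The middle equality is Theorem \ref{mixing}(1), which applies because $\e$ is small.
\end{proof}

\subsection{Existence of ladders}
Fix $R_0\ge1$, and let $\omega_t$ be the restriction of $\omega$ to the set $|h(x)-t|\le R_0$. By Lemma \ref{volume}(1), prescribing the components of $x$ at some primes gives a set of $\omega_t$-mass bounded by a constant times the product of the local masses.

Call the \emph{shape} of $x$ the set of cells that contain a component of $x$, together with its remaining components. By the bound just stated, outside a set of mass $o(1)$ no interval contains two primes of $x$, and the sum of $1/\sigma$ over the cells of $x$ is $o(1)$. We consider only such shapes. Given the shape, $\omega$ makes the components in the cells independent random elements of those cells, and $h(x)$ is constant up to $o(1)$.

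Call a scale $\sigma$ \emph{good} for $x$ if the following holds. For each $\alpha\in\cA$, exactly $\lfloor\e^{-3}s_{0,\alpha}\rfloor$ cells of $D_\alpha$ with size in $[(1-\e/4)\sigma,\sigma]$ occur in $x$. If $B$ is the size of the block they form, the other primes below $e^\sigma$ contribute at most $\e B/2$ to $|h(x)|$. We round the cutoffs here to endpoints of intervals. The block is then short, and it satisfies the conditions on a single block in Definition \ref{ladder}.

\begin{Lem}\label{exist}
Let $\eta>0$ and $\eta'>0$. There is $A$ such that, outside a set of $\omega_t$-mass $\eta$, the shape of $x$ defines an $A$-ladder with the following properties. Its blocks come from good scales $\sigma_i=2^{-n_i}\ell\le\eta'\ell$, and $y_i$ is the part of $x$ at the primes above $e^{\sigma_i}$.
\end{Lem}

\begin{proof}
First give the components at the primes below $e^{\sigma_0}$, where $\sigma_0=2^{-n_0}\ell$, the product of the normalized local measures. The primes below $e^\sigma$ then contribute $O(\sigma)$ to $|h|$ on average. The numbers of cells in the stated windows are asymptotically independent Poisson variables.

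Let $n\ge n_0$ and $r=\lceil n^{1/40}\rceil$. Consider the $r$ scales $\sigma=2^{-n-lr}\ell$, $1\le l\le r$. At each of them, consider the event that the block is present and that the other primes with $2^{-r}\sigma<\log p\le\sigma$ contribute at most $\e B/4$. These events are independent, and their probabilities are at least some $c(\e)>0$. The smaller primes contribute more than $\e B/4$ with probability $O(2^{-r})$. So the probability that none of the $r$ scales is good is $O((1-c(\e))^r+r2^{-r})$, which is summable in $n$.

Hence, with probability tending to $1$ as $n_0\to\infty$, the good indices start within $O(n_0^{1/20})$ of $n_0$ and have gaps $O(n^{1/20})$, down to $\sigma=(\log\ell)^3$. They then form an $A$-ladder, with $A$ depending on $n_0$.

To pass to $\omega_t$, discard the $x$ whose primes below $e^{\sigma_0}$ contribute more than $\min t_\alpha/2$ to $|h(x)|$. These have mass $O(2^{-n_0})$. On the rest, the law of the small primes is bounded by a constant times the product probability. Indeed, its normalizing factor is $\asymp\sigma_0^{\#\cA}$, and the second bound in Lemma \ref{volume}(1) applies to the large primes.
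\end{proof}

\subsection{The lower bound}

\begin{Prop}\label{lower}
There are $\varphi\ge0$ and $F\ge0$ such that $N_t(\varphi,F)\gg1$.
\end{Prop}

\begin{proof}
Let $\sigma_0=\eta'\ell$, where the small constant $\eta'$ will be chosen last. We consider the $x$ satisfying two conditions.

First, the primes below $e^{\sigma_0}$ contribute at most $\sigma_0/\e$ to $|h(x)|$. They also contain a sequence of good scales as in the proof of Lemma \ref{exist}, starting above $\sigma_0/A_1$ and with ratios governed by $A_1$. For a suitable $A_1$ depending only on $\e$, such configurations have measure $\gg\sigma_0^{\#\cA}$.

Second, all other components lie in cells of size between $\sigma_0$ and $2\sigma_0$, and $|h(x)-t|\le R_0$. For each $\alpha$, use $\lfloor2t_\alpha/3\sigma_0\rfloor$ primes. Choose all but one with logarithm close to the required average, and choose the last to meet the constraint on $h_\alpha$. By the prime ideal theorem this has measure $\gg_{\eta'}1/\ell$ for each $\alpha$. Altogether, these $x$ have $\omega_t$-mass $\gg_{\eta'}1$.

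Group some of the large cells into blocks $g_1,\dots,g_{i_1}$, with directions within $\e$ of $s_0$. Take $B_1=c\ell$, with $c$ so small that $t-B_is_0\in\cC$ for all $i$. Take $B_{i+1}=(1+O(\e))\e^2B_i$, and stop when $\e^{-3}\sigma_0\le B_{i_1}\le2\e^{-5}\sigma_0$. Put the remaining large cells into $u_0$, and continue with the good scales below $\sigma_0$. This is an $A$-ladder with $A$ independent of $\eta'$. Its blocks are short from $i_1$ on, and $i_1\to\infty$ as $\eta'\to0$.

For $i\le i_1$, the element $y_i$ is a random element of a block with cells of size at most $2\sigma_0$. Its vector is within $O(\e B_i)$ of $\cC$. By \eqref{smoothdepth} with $R=\e B_i$, we have $d(y_i)\ll\e B_i$ with probability $1-o(1)$. So $\PP(\cG_{i_1})=1-o(1)$ if $C_0$ is large enough.

Choose $\psi=\psi_\varphi$ with $0\le\psi\le1$ and with $\Pi\psi\ge3/4$ on the relevant bounded range of $\lambda$. Fix $\eta'$ so that Proposition \ref{descent} applies with $\eta=1/16$. Then $\EE\,\psi(x)\ge1/2-o(1)$ for each of our shapes. Conclude by \eqref{unfold}.
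\end{proof}

\subsection{The cusp at the largest scale}
The following is \cite[Theorem 2, formula (4)]{TTT} for the group $\SL_n$ over $\Q$. The constant simplifies because $\SL_n$ is rational and has trivial Picard group.

\begin{Thm}[\cite{TTT}]\label{ttt}
Let $X^\sharp$ be a smooth projective one-sided equivariant compactification of $\SL_n$. Define $h^\sharp$ and $\kappa^\sharp$ as above, and let $\tau^\sharp$ be Peyre's measure. For $\varphi\in C(X^\sharp(\A))$ and $F\in C_c(\Pic(X^\sharp)^\vee_\R)$,
$$e^{-\langle\kappa^\sharp,t\rangle}\sum_{\gamma\in\SL_n(\Q)}\varphi(\gamma)F(h^\sharp(\gamma)-t)\longrightarrow\int\varphi\,d\tau^\sharp\int F(u)e^{\langle\kappa^\sharp,u\rangle}du$$
as $|t|\to\infty$ with $t/|t|$ in a compact subset of the interior of $\Eff(X^\sharp)^\vee$.
\end{Thm}

\begin{Lem}\label{cusp}
There is $C_1$ such that, for each $\eta>0$, the following set has $\omega$-measure $o(1)$: the set of $x\in\Xi$ having no prime below $e^{\eta\ell}$, with $|h(x)|\le2\ell$ and
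$$d(x)>C_1\dist(h(x),\cC)+\eta\ell .$$
\end{Lem}

\begin{proof}
If $\bG/R(\bG)$ is anisotropic, then $d$ is bounded and there is nothing to prove. In general, embed $\bG$ in $\SL_n$ by a representation containing $\mathfrak s$ as a summand. By Sumihiro's theorem and equivariant resolution, $\SL_n\times^\bG X$ is an open subset of a smooth projective equivariant compactification $X^\sharp$ of $\SL_n$. Define $\Xi^\sharp$ and $\omega^\sharp$ using all its boundary divisors. Let $d^\sharp$ be the maximal degree of a subspace of $\Q^n$, so that $d\le d^\sharp+O(1)$.

Each $D_\alpha$ induces a boundary divisor of $X^\sharp$. For $S$ large, the inclusion of cosets $\Xi\to\Xi^\sharp$ preserves $h$, extended by zero. It also preserves the measure of each coset, because both measures are normalized Weil measures. Effective classes on $X^\sharp$ restrict to effective classes on $X$, since their base loci miss $\SL_n$. So $\cC\subset\Eff(X^\sharp)^\vee$.

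Apply \eqref{unfold} to $X^\sharp$, and use a partition of unity on $\SL_{n,S}$. Theorem \ref{ttt} then says that the image of $\omega^\sharp_t$ in $\SL_n(\A)/\SL_n(\Q)$ becomes equidistributed; the constants match by the computation in Section \ref{s-peyre}. In particular,
\begin{equation}\label{tight}
\omega^\sharp\{x^\sharp:|h^\sharp(x^\sharp)-t^\sharp|\le1,\ d^\sharp(x^\sharp)\ge\eta\ell/2\}=o(1)
\end{equation}
whenever $t^\sharp/\ell$ is a fixed interior point of $\Eff(X^\sharp)^\vee$.

Let $x$ be in the set to be estimated, and put $r=\dist(h(x),\cC)+\eta'\ell$ with $\eta'$ small. Starting from the nearest point of $\cC$, move a distance $O(r)$ in a fixed interior direction. This gives a point $t^\sharp$ such that all coordinates of $t^\sharp-h(x)$ lie between $r$ and $O(r)$. We can choose $t^\sharp/\ell$ in a fixed finite set of interior points.

By Lemma \ref{volume}, the $x''\in\Xi^\sharp$ that share no prime with $x$ and satisfy $|h^\sharp(xx'')-t^\sharp|\le1$ have measure $\gg1$. By \eqref{lip}, $d^\sharp(xx'')\ge d(x)-O(r)\ge\eta\ell/2$, provided that $C_1$ is large and $\eta'$ is small. A product $xx''$ has $O(1/\eta)$ primes above $e^{\eta\ell}$, so it arises from $O_\eta(1)$ elements $x$. The lemma now follows from \eqref{tight}.
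\end{proof}

\begin{Thm}\label{box}
As $\ell\to\infty$, the sum $N_t(\varphi,F)$ tends to the right side of \eqref{mainterm}, uniformly for $t/\ell\in\Sigma$.
\end{Thm}

\begin{proof}
Let $\eta>0$. Take $A$ from Lemma \ref{exist}, with $\eta'$ so small that $t-B_is_0\in\cC$ for all $i$. Then take $i_1$ from Proposition \ref{descent}. For $i\le i_1$, the scale $\sigma_i$ is one of boundedly many fixed multiples of $\ell$, and $\dist(h(y_i),\cC)\ll\e B_i$. If $C_0$ is large enough in terms of $C_1$, Lemmas \ref{cusp} and \ref{volume}(1) show that $\cG_{i_1}$ fails on a set of $\omega_t$-mass $o(1)$.

So Proposition \ref{descent} applies to all shapes outside a set of mass $\eta+o(1)$. On each shape, $F(h(x)-t)$ is constant up to $o(1)$. Letting $\eta\to0$, we may replace $\psi_\varphi$ by $\Pi\psi_\varphi$ in \eqref{unfold}.
\end{proof}

\subsection{Counting}
For $\gamma\in\bG(\Q)_Y$ we have $\He(\gamma)^a=e^{\langle\kappa,h^S(\gamma)\rangle}\He_S(\gamma)^a$, where $\He_S$ is a positive continuous function on $\bG_S$. On $\cV$ we have $\langle\kappa,\cdot\rangle=a\langle L,\cdot\rangle$, which is positive on $\cC\setminus\{0\}$. Define $\alpha_\cC>0$ by
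$$\int_{t\in\cC,\ \langle\kappa,t\rangle\le R}e^{\langle\kappa,t\rangle}dt\sim\alpha_\cC\,e^RR^{b-1}\qquad(R\to\infty).$$
Summing Proposition \ref{lower} over disjoint boxes with centres in $\R_+\Sigma$ gives $N(T)\gg T^a(\log T)^{b-1}$. With Proposition \ref{upper}, this proves Theorem \ref{order} in the rigid case.

Next let $\varphi\in C_c(\bG_S)$. Choose $F_0$ with $F_0^\flat=1$ on $-\lambda(\operatorname{supp}\varphi)$, and insert $1=\int_\cV F_0(h^S(\gamma)-t)\,dt$ into the count. By Proposition \ref{upper}(1) and \eqref{below}, the $t$ outside $\R_+\Sigma$ contribute an arbitrarily small proportion when $\Sigma$ is large. So do the $t$ for which $\langle\kappa,t\rangle$ is far below $a\log T$. To the remaining $t$ we apply Theorem \ref{box}. We may approximate the condition $\He\le T$ by continuous functions, since the limit measure gives no mass to its boundary. The result is
\begin{equation}\label{formula}
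\lim_{T\to\infty}\frac1{T^a(\log T)^{b-1}}\sum_{\substack{\gamma\in\bG(\Q)_Y\\ \He(\gamma)\le T}}\varphi(\gamma)=\frac{a^{b-1}\alpha_\cC\,\rho_S}{\tau_\bG}\sum_{\chi\in\cX_S}\int_{\bG_S}\varphi\,\chi\,\He_S^{-a}\,dg .
\end{equation}
By Proposition \ref{upper}, this extends to $\varphi\in C(\prod_{v\in S}X(\Q_v))$.

A point outside $\bG(\Q)_Y$ meets a component of $E$ at a prime $p\notin S$, so $\langle E,h(\gamma)\rangle\ge c\log p-O(1)$. By Proposition \ref{upper}(2), such points contribute an arbitrarily small proportion when $S$ is large. Therefore, for $\varphi$ depending on finitely many places, the right side of \eqref{formula} converges as $S$ increases, and its limit is the limit for the full count. We call it $c\,\mu(\varphi)$, where $\mu(1)=1$. We have $c>0$ by the lower bound. This proves Theorems \ref{main} and \ref{distribution} in the rigid case, apart from the assertions about $-K_X$.

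\section{Arithmetic fibrations}\label{s-fib}

Now let $L$ be arbitrary. For sufficiently divisible $n$, the system $|nE|$ defines the Iitaka fibration of $E$. It is $\bG$-equivariant, and it restricts to a morphism $f:\bG\to\bG/\bM$, where $\bM$ is a closed subgroup. After an equivariant blow-up, which does not change $a$ and $b$ \cite{HTT}, we may assume that $f$ extends to a morphism on $X$. Over $\bG/\bM$ we then have $X=\bG\times^\bM X_1$, where the fibre $X_1$ is smooth.

By Iitaka's theorem and homogeneity, $X_1$ is geometrically irreducible and $E|_{X_1}$ has Iitaka dimension zero. So $\bM$ is connected. It has positive dimension because $E$ is not big. The restriction $L|_{X_1}$ is big and rigid, with the same invariant $a$. Let $b'$ be its second invariant.

\begin{Lem}\label{bb}
We have $b'\ge b$.
\end{Lem}

\begin{proof}
Let $\cF_1$ be the span of the components of the rigid divisor on $X_1$. It has codimension $b'$ in $\Pic(X_1)_\R$. It suffices to show that a rational class $M$ on $X$ whose restriction lies in $\cF_1$ belongs to the span of $\cF$.

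Each of these components has the form $D_\alpha\cap X_1$, and it lies in the base locus of $|nE|$. That locus is $\bG$-stable, so it contains $D_\alpha$, and $D_\alpha\in\cF$. After subtracting a combination of such $D_\alpha$, we may assume that $M$ is trivial on $X_1$. It is then trivial on all fibres over $\bG/\bM$, hence on the generic fibre. So $M$ is equivalent to a combination of prime divisors that do not dominate the base. Each of these is contained in the preimage of a hypersurface section of the base, and so it lies in $\cF$.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{order}, \ref{main} and \ref{distribution}]
For $z=f(\gamma)$ with $\gamma\in\bG(\Q)$, the fibre $\gamma X_1$ is a one-sided compactification of $\gamma\bM\gamma^{-1}$, with open orbit $\gamma\bM$. The rigid case, applied to one fibre, gives $N(T)\gg T^a(\log T)^{b'-1}$. By Lemma \ref{bb} and Proposition \ref{upper}, we have $b'=b$, and Theorem \ref{order} follows.

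If $\bG/R(\bG)$ is anisotropic, so is $\bM/R(\bM)$, in accordance with Remark \ref{dependence}. On each fibre, the rigid case gives an asymptotic formula with a constant $c_z>0$ and a limit measure $\mu_z$. The logarithmic height of $f(\gamma)$ is at most $n\langle E,h(\gamma)\rangle+O(1)$. So the points with $\langle E,h(\gamma)\rangle\le R$ lie on finitely many fibres, by Northcott's theorem. Proposition \ref{upper}(2) bounds the contribution of all other points. Hence $c=\sum_zc_z$ is finite, and both theorems hold with this constant and with $\mu=c^{-1}\sum_zc_z\mu_z$.
\end{proof}

\section{Manin's and Peyre's conjectures}\label{s-peyre}

It remains to consider $L=-K_X$, which is big \cite{FZ}. Here $a=1$, $E=0$, $\cA=J$, $Y=X$, $\bH=\tilde\bG$ and $b=\operatorname{rank}\Pic(X)$. Formula \eqref{formula} does not depend on the scaling of the Haar measure, so we use Tamagawa measure. We identify the three factors of the formula in turn.

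First, the closure of $\bG(\Q)$ in $\bG_S$ is $\bG(\Q)\pi(\tilde\bG_S)$ \cite[\S9]{Co}. So $\cX_S$ is dual to the defect of weak approximation $A(\bG)$. Therefore $\sum_{\chi\in\cX_S}\chi$ is $\#A(\bG)$ times the indicator of this closure.

Second, there is an equality of Artin $L$-functions
$$L(s,\Pic(X_{\bar\Q}))=\prod_\alpha\zeta_{F_\alpha}(s)\big/L(s,X^*(\bG_{\bar\Q})).$$
The number $\rho_S$ is the product of the residues of the $\zeta_{F_\alpha}$ with the Euler product of the masses of the $\omega_p$, regularized by these zeta functions. Hence $\rho_S\He_S^{-1}dg$ is the projection to $\bG_S$ of Peyre's measure $\tau_X$.

Third, the boundary divisors generate a subgroup of index $\#\Pic(\bG)$ in $\Pic(X)$. So $\alpha_\cC=\#\Pic(\bG)\cdot\alpha(X)$. Here $\alpha(X)$ is the volume of the slice $\langle-K_X,\cdot\rangle=1$ of $\Eff(X)^\vee$, normalized by the lattice dual to $\Pic(X)$.

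Let $\ker^1(\bG)$ be the kernel of $H^1(\Q,\bG)\to\prod_vH^1(\Q_v,\bG)$. We use Sansuc's formulas \cite[Theorems 9.5 and 10.1]{Sa}, which are unconditional by the work of Kottwitz and Chernousov:
$$\tau_\bG=\frac{\#\Pic(\bG)}{\#\ker^1(\bG)},\qquad\beta(X):=\#H^1(\Q,\Pic(X_{\bar\Q}))=\#A(\bG)\cdot\#\ker^1(\bG).$$
The closure of $\bG(\Q)$ in $X(\A)$ is the Brauer--Manin set \cite{Sa}, so it is also the closure of $X(\Q)$. Substituting in \eqref{formula}, we obtain, for all $\varphi\in C(X(\A))$,
$$\lim_{T\to\infty}\frac1{T(\log T)^{b-1}}\sum_{\gamma\in\bG(\Q):\,\He(\gamma)\le T}\varphi(\gamma)=\alpha(X)\beta(X)\int_{\overline{X(\Q)}}\varphi\,d\tau_X .$$
This is Peyre's prediction, and it completes the proofs of Theorems \ref{main} and \ref{distribution}.

\end{document}
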